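\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ques}[thm]{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hd}{\dim_{\mathrm H}}
\newcommand{\pd}{\dim_{\mathrm P}}
\newcommand{\ubd}{\overline{\dim}_{\mathrm B}\,}
\newcommand{\lbd}{\underline{\dim}_{\mathrm B}\,}
\newcommand{\as}{\dim^\theta_{\mathrm A}}
\newcommand{\qad}{\dim_{\mathrm{qA}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Kak}{\mathsf K}

\title{On the Marstrand projection theorem for polynomial families of maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By Marstrand's theorem, almost all orthogonal projections of a Borel set have the same Hausdorff dimension. We show that the Kakeya maximal estimate, whose proof in all dimensions has recently been announced, extends this to every family of maps that depends polynomially or rationally on its parameters. No transversality, curvature or regularity is assumed. The Hausdorff, packing and box dimensions of the image are almost surely constant, and the constant is the largest value taken anywhere in the family. The main step is a sharp $L^p$ inequality, and the theorem in turn contains the Kakeya conjecture. We deduce almost sure bounds for the Assouad spectrum, and the almost sure constancy of the dimensions of self-affine sets for arbitrary contracting matrices. Finally, and independently of the Kakeya estimate, we show that Marstrand's theorem for the Assouad spectrum and the quasi-Assouad dimension fails even for a strongly separated self-similar set.
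\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dimension theory}

We denote the Hausdorff, packing, lower box and upper box dimensions by $\hd$, $\pd$, $\lbd$ and $\ubd$; see \cite{Mat95}. Let $N_r(A)$ be the least number of balls of radius $r$ that cover $A$. For $\theta\in(0,1)$, the \emph{Assouad spectrum} $\as X$ of Fraser and Yu \cite{FY} is the infimum of those $\alpha$ for which some constant $C$ satisfies
\[
N_{R^{1/\theta}}\bigl(X\cap B(x,R)\bigr)\le C\,(R/R^{1/\theta})^{\alpha}
\qquad (x\in X,\ 0<R<1).
\]
Its limit as $\theta\uparrow1$ is the \emph{quasi-Assouad dimension} $\qad X$.

\subsection{Dimensions of projections}

A \emph{Marstrand theorem} says that the dimension of the image of a set is the same for almost every member of a family of maps. For orthogonal projections, Marstrand \cite{Mar} and Mattila \cite{Mat75} proved this for the Hausdorff dimension. Falconer and Howroyd \cite{FH} proved it for the packing dimension, and the box dimensions behave in the same way. Falconer, Fraser and K\"aenm\"aki \cite{FFK} showed, using unbounded sets, that it fails for the Assouad spectrum. They also obtained almost sure lower and upper bounds for the spectrum of a projection.

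One can vary the family as well as the notion of dimension. The classical proofs need transversality \cite{PS}, which restricted families of projections usually lack. Lower bounds for such families are given in \cite{JJK}, and Gan, Guo and Wang \cite{GGW} found the exact almost sure Hausdorff dimension for projections onto osculating spaces of non-degenerate curves. For a degenerate family, the dimension of the image may depend on the set in a complicated way, and even constancy is not clear. F\"assler and Orponen \cite{FO} established it for the family of subspaces containing a fixed subspace. Smoothness alone is not enough: multiply the identity by a smooth function of the parameter that vanishes exactly on a half-line.

The problem is tied to Kakeya sets, because the maps $(a,v)\mapsto a+tv$ send a family of lines to the slices of its union. Keleti \cite{Kel} and Keleti and M\'ath\'e \cite{KM} related the Kakeya conjecture to dimension statements about such unions, and the case of our theorem with affine dependence on one parameter is essentially a reformulation of statements of that kind. We show that the Kakeya estimate governs \emph{all} polynomial and rational families.

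\subsection{The Kakeya maximal estimate}\label{sec:kakeya}

For $f\in L^n(\R^n)$ and $e\in S^{n-1}$, let $f^*_\delta(e)$ be the supremum of the averages of $|f|$ over $\delta$-neighbourhoods of unit segments parallel to $e$. We write $\Kak_n$ for the following statement: for every $\eta>0$ there is $C_\eta$ such that
\begin{equation}\tag{$\Kak_n$}
\|f^*_\delta\|_{L^n(S^{n-1})}\le C_\eta\,\delta^{-\eta}\|f\|_{L^n(\R^n)}
\qquad (f\in L^n(\R^n),\ 0<\delta<1).
\end{equation}
C\'ordoba \cite{Cor} proved $\Kak_2$. Following the solution of the Kakeya set conjecture in $\R^3$ by Wang and Zahl \cite{WZ}, a proof of $\Kak_3$ was given in \cite{OAI}. In general $\Kak_n$ follows from Sogge's local smoothing conjecture; see \cite{Tao}. A recent manuscript of OpenAI gives a proof of that conjecture in every dimension, as reported in \cite{Kul}. We have not checked these manuscripts. Each result below that uses $\Kak_n$ therefore lists it as a hypothesis, with the value of $n$ that is needed.

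\section{Main results}

\subsection{A Marstrand theorem for polynomial and rational families}

Let $\Omega$ be a compact metric space. A \emph{polynomial family} of degree at most $k\ge1$ consists of maps
\[
P_\lambda(x)=\sum_{|\alpha|\le k}\lambda^\alpha f_\alpha(x),
\qquad \lambda\in\R^q,
\]
where the $f_\alpha\colon\Omega\to\R^m$ are arbitrary continuous functions. A \emph{rational family} has the form $P_\lambda/Q_\lambda$, where $Q_\lambda$ is a real-valued polynomial family, also of degree at most $k$. In either case we call the maps $F_\lambda$. We write $\Lambda$ for the open set of parameters at which the denominator has no zero in $\Omega$, so that $\Lambda=\R^q$ for a polynomial family. Put
\[
\kappa=\begin{cases}km&\text{for a polynomial family,}\\ k(m+1)&\text{for a rational family,}\end{cases}
\qquad p=1+\frac1\kappa,\qquad p'=\kappa+1.
\]
After a change of coordinates in the target, this covers orthogonal projections along any rationally parametrised set of subspaces. It also covers radial projections and squared distances whose centres move on a rational curve.

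Let $\mathcal D_j$ be the partition into dyadic cubes of side $2^{-j}$, and let $D_j(y)$ be the cube containing $y$. For a finite measure $\sigma$ on a Euclidean space, set
\[
S_j(\sigma)=\sum_{D\in\mathcal D_j}\sigma(D)^p .
\]
Our basic estimate says that, on average, the family concentrates a measure no more than any one of its members does.

\begin{thm}\label{thm:Lp}
Assume $\Kak_{\kappa+1}$. For every compact $\Lambda'\subset\Lambda$ and every $\eta>0$ there is $C$ such that
\[
\int_{\Lambda'}S_j(F_\lambda\nu)\,d\lambda\le C\,2^{\eta j}\,S_j(F_{\lambda_0}\nu)
\]
for all $\lambda_0\in\Lambda'$, all $j\ge1$ and all finite Borel measures $\nu$ on $\Omega$.
\end{thm}

The proof is in Section \ref{sec:Lp}. For polynomial families the exponent cannot be raised. Indeed, take $F_\lambda(x)=\lambda^kx$ with $\lambda\in[0,1]$ and $\lambda_0=1$, and let $\nu$ be Lebesgue measure on $[0,1]^m$. For any exponent $p>1$, the ratio of the integral to $S_j(F_{1}\nu)$ is at least a constant times $\int_{2^{-j/k}}^1\lambda^{-km(p-1)}\,d\lambda$. This grows exponentially in $j$ when $p>1+1/(km)$.

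Theorem \ref{thm:Lp} gives a pointwise comparison that holds at all small scales at once.

\begin{thm}\label{thm:measures}
Assume $\Kak_{\kappa+1}$. Let $\mu$ be a Borel probability measure on $\Omega$, let $\lambda_0\in\Lambda$, and let $0<\eps\le m$. For all $\lambda\in\Lambda$ outside a set of Hausdorff dimension at most $q-\eps/\kappa$, and for $\mu$-almost all $x$,
\[
F_\lambda\mu\bigl(D_j(F_\lambda x)\bigr)\le 2^{\eps j}\,F_{\lambda_0}\mu\bigl(D_j(F_{\lambda_0}x)\bigr)
\qquad\text{for all large } j.
\]
\end{thm}

For sets we obtain the main result of the paper.

\begin{thm}\label{thm:sets}
Assume $\Kak_{\kappa+1}$. Let $X\subset\Omega$ be a non-empty analytic set, and let $\dim$ be any of $\hd$, $\pd$, $\lbd$, $\ubd$. Write $s=\sup_{\lambda\in\Lambda}\dim F_\lambda X$. Then
\[
\dim F_\lambda X=s\qquad\text{for Lebesgue almost all }\lambda\in\Lambda .
\]
Moreover, for $0<\eps\le m$,
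\[
\hd\{\lambda\in\Lambda:\dim F_\lambda X<s-\eps\}\le q-\eps/\kappa .
\]
\end{thm}

Both theorems are proved in Section \ref{sec:dim}. One good parameter thus forces almost all parameters to be good, even if it is a very special point of the family. For example, suppose that a polynomial family of linear maps $\R^d\to\R^m$ includes maps with the same kernels as the projections onto the $m$-dimensional osculating spaces of the moment curve. These may occupy only a null set of parameters. By \cite{GGW} and Theorem \ref{thm:sets}, the whole family satisfies $\hd F_\lambda X=\min\{m,\hd X\}$ almost surely.

Some input of Kakeya strength is unavoidable. Let $K\subset\R^{m+1}$ be a compact set containing a unit segment in every direction. By countable subadditivity and compactness, there are an interval $I$ and a compact set $X$ of pairs $(a,v)\in\R^m\times\R^m$ such that $(a+tv,t)\in K$ for all $t\in I$, and such that the vectors $v$ fill a set of positive measure. Apply the conclusion of Theorem \ref{thm:sets} to $F_\lambda(a,v)=\lambda_1a+\lambda_2v$. As $\hd F_{(0,1)}X=m$, the slice of $K$ at almost every height $t\in I$ has dimension $m$. Marstrand's slicing inequality then gives $\hd K=m+1$.

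\subsection{Almost sure bounds for the Assouad spectrum}

Now let $\pi_\lambda\colon\R^d\to\R^m$ be linear maps whose entries are polynomials of degree at most $k$ in $\lambda\in\R^q$, and let $\kappa=km$. The capacity profile of \cite{FFK} is replaced in this setting by
\[
\dim_{\mathrm A}^{\theta,\pi}X=\limsup_{R\downarrow0}\ \sup_{x\in X,\ |\lambda|\le1}
\frac{\log N_{R^{1/\theta}}\bigl(\pi_\lambda(X\cap B(x,R))\bigr)}{\log(R/R^{1/\theta})}.
\]

\begin{thm}\label{thm:spectrum}
Assume $\Kak_{\kappa+1}$. Let $X\subset\R^d$ be non-empty and let $\theta\in(0,1)$.
\begin{enumerate}
\item For almost all $\lambda$, we have $\as\pi_\lambda X\ge\dim_{\mathrm A}^{\theta,\pi}X$.
\item If $X$ is bounded and some $\pi_{\lambda_0}$ is bi-Lipschitz on $X$, then for almost all $\lambda$,
\[
\as X\ \le\ \as\pi_\lambda X\ \le\ \frac1{\kappa+1}\Bigl(\kappa\,\frac{\ubd X}{1-\theta}+\as X\Bigr).
\]
\end{enumerate}
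\end{thm}

The proof is in Section \ref{sec:spectrum}. When $\kappa=1$, the upper bound is the expression obtained by tube counting in \cite{FFK}, where the bi-Lipschitz assumption is not needed.

\subsection{An application to self-affine sets}

Fix $d\times d$ matrices $A_1,\dots,A_N$ of norm less than $1$. For $a=(a_1,\dots,a_N)\in\R^{dN}$, let $K_a$ be the attractor of the maps $x\mapsto A_ix+a_i$. If all the norms are less than $1/2$, then for almost all $a$ the Hausdorff and box dimensions of $K_a$ are given by Falconer's formula \cite{Fal,Sol}. Under the same restriction, constancy for general subsets of the coding space is proved in \cite{FLM}. For larger norms the formula can fail \cite{Edg}. Constancy survives.

\begin{cor}\label{cor:affine}
Assume $\Kak_{d+1}$, and let $\dim$ be any of $\hd$, $\pd$, $\lbd$, $\ubd$. Then
\[
\dim K_a=\max_{b\in\R^{dN}}\dim K_b\qquad\text{for almost all }a\in\R^{dN}.
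\]
The same holds when $a$ and $b$ are confined to an affine subspace of $\R^{dN}$.
\end{cor}

This is Theorem \ref{thm:sets} with $k=1$, $m=d$ and $X=\Omega=\{1,\dots,N\}^{\mathbb N}$, because the coding map $\omega\mapsto\sum_{n\ge0}A_{\omega_1}\cdots A_{\omega_n}a_{\omega_{n+1}}$ is linear in $a$. In particular, if Falconer's formula holds for a single choice of translations, then it holds for almost every choice, since it is always an upper bound.

\subsection{There is no Marstrand theorem for the spectrum of self-similar sets}

The Assouad spectrum cannot be added to Theorem \ref{thm:sets}, however regular the set. The next result does not use the Kakeya estimate. We write $P_V$ for the orthogonal projection onto $V$, and $G(4,1)$ for the space of lines through the origin in $\R^4$.

\begin{thm}\label{thm:example}
For every $s_0\in(0,1)$ there are a self-similar set $X\subset\R^4$ with the strong separation condition and dimension $s<s_0$, a number $\theta_0<1$, and non-empty open sets $I_s,I_1\subset G(4,1)$ such that
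\begin{enumerate}
\item $\as P_VX=s$ for all $V\in I_s$ and all $\theta\in(0,1)$,
\item $\as P_VX=1$ for all $V\in I_1$ and all $\theta\in[\theta_0,1)$.
\end{enumerate}
In particular, $\qad P_VX$ is not almost surely constant.
\end{thm}

The construction is in Section \ref{sec:example}. The projections here are not themselves self-similar. The example therefore does not decide the conjecture, recalled in \cite{FFK}, that self-similar subsets of the line have constant Assouad spectrum, and we do not settle that conjecture. Theorem \ref{thm:sets} also has limits. It identifies the almost sure value only as a maximum, and its proof needs a rational parametrisation.

\begin{ques}
Does Theorem \ref{thm:sets} hold for real-analytic families of linear maps with a connected parameter space?
\end{ques}

In the proofs, $A\lesssim B$ and $A=O(B)$ mean that $|A|\le CB$ for a constant $C$ independent of the scale and of the measure in question. We write $A\approx B$ if $A\lesssim B\lesssim A$.

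\section{From polynomial curves to lines: proof of Theorem \ref{thm:Lp}}\label{sec:Lp}

We first treat straight lines by duality. We then turn a polynomial curve into a line in a larger space by adding uniformly distributed coordinates, whose contributions to the two sides of the inequality cancel. The algebra is the usual linearisation of a matrix polynomial. The idea of lifting a curved Kakeya problem to a straight one in higher dimension appears in work of Nadjimzadah \cite{Nad}.

By homogeneity we may assume that $\nu$ is a probability measure. Fix $j$, put $\delta=2^{-j}$, and write $S(Y)$ for $S_j$ of the law of a random vector $Y$. We use three elementary facts.
\begin{enumerate}
\item[(S1)] A bi-Lipschitz change of $Y$, or a perturbation of size $O(\delta)$, changes $S(Y)$ by a bounded factor.
\item[(S2)] If $W\in\R^l$ is bounded, then $S(Y,W)\gtrsim\delta^{l(p-1)}S(Y)$.
\item[(S3)] If, in addition, the conditional law of $W$ given $Y$ has bounded density, then $S(Y,W)\approx\delta^{l(p-1)}S(Y)$.
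\end{enumerate}
For (S1), each cube of either description meets boundedly many cubes of the other. For (S2), apply H\"older's inequality over the $O(\delta^{-l})$ cubes that $W$ can visit. For (S3), use the bound $\mathbb P(Y\in D,\,W\in D')\lesssim\delta^l\,\mathbb P(Y\in D)$.

\subsection{Lines}

\begin{lem}\label{lem:lines}
Assume $\Kak_{\kappa+1}$. If $a,v$ are random vectors in a fixed bounded subset of $\R^\kappa$, with any joint distribution, then for every $\eta>0$,
\[
\int_0^1S(a+tv)\,dt\lesssim\delta^{-\eta}S(v).
\]
\end{lem}

\begin{proof}
Let
\[
T(a,v)=\{(y,t)\in\R^\kappa\times[0,1]:|a+tv-y|\le\sqrt\kappa\,\delta\},
\qquad g(y,t)=\mathbb P\bigl((y,t)\in T(a,v)\bigr).
\]
If $y\in D\in\mathcal D_j$, then $g(y,t)\ge\mathbb P(a+tv\in D)$. Hence
\begin{equation}\label{eq:g}
\delta^\kappa\int_0^1S(a+tv)\,dt\le\|g\|_p^p .
\end{equation}

Let $f\ge0$ satisfy $\|f\|_{p'}=1$, and recall that $p'=\kappa+1$. Write $e(w)$ for the unit vector in the direction of $(w,1)$. For every $w\in D_j(v)$, the set $T(a,v)$ is covered by $O(1)$ $\delta$-neighbourhoods of unit segments parallel to $e(w)$. Thus $\int_{T(a,v)}f\lesssim\delta^\kappa f^*_\delta(e(w))$. We average over $w\in D_j(v)$, take expectations, and apply H\"older's inequality to get
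\begin{align*}
\int fg&\lesssim\delta^\kappa\sum_{D\in\mathcal D_j}\mathbb P(v\in D)
\Bigl(\delta^{-\kappa}\int_Df^*_\delta(e(w))^{p'}\,dw\Bigr)^{1/p'}\\
&\lesssim\delta^{\kappa/p}\,S(v)^{1/p}\,\|f^*_\delta\|_{L^{p'}(S^{\kappa})}.
\end{align*}
The last step uses that $w\mapsto e(w)$ is bi-Lipschitz on bounded sets. By $\Kak_{\kappa+1}$ and duality, $\|g\|_p^p\lesssim\delta^{\kappa-\eta}S(v)$. Now use \eqref{eq:g}.
\end{proof}

\subsection{Polynomial curves}

\begin{lem}\label{lem:curves}
Let $\kappa=km$ and assume $\Kak_{\kappa+1}$. Let $G(t)=\sum_{i=0}^kb_it^i$, where $b_0,\dots,b_k$ are random vectors in a fixed bounded subset of $\R^m$. Then for every $\eta>0$,
\[
\int_0^1S(G(t))\,dt\lesssim\delta^{-\eta}S(b_k).
\]
\end{lem}

\begin{proof}
Take $U_1,\dots,U_{k-1}$ uniformly distributed on $[0,1]^m$, independent of each other and of $(b_0,\dots,b_k)$. Set $U_0=0$ and $U_k=b_k$, and define
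\[
L_i(t)=b_i-U_i+tU_{i+1}\qquad(0\le i\le k-1).
\]
Then $L(t)=(L_0(t),\dots,L_{k-1}(t))$ is a random line $a+tv$ in $\R^{km}$, with $v=(U_1,\dots,U_{k-1},b_k)$. By (S3),
\begin{equation}\label{eq:direction}
S(v)\approx\delta^{m(k-1)(p-1)}S(b_k).
\end{equation}
The added variables telescope:
\[
\sum_{i=0}^{k-1}t^iL_i(t)=G(t).
\]
So $L(t)$ and $(G(t),L_1(t),\dots,L_{k-1}(t))$ differ by an invertible linear map, which is uniformly bi-Lipschitz for $t\in[0,1]$. By (S1) and (S2),
\begin{equation}\label{eq:slice}
S(L(t))\gtrsim\delta^{m(k-1)(p-1)}S(G(t)).
\end{equation}
Insert \eqref{eq:direction} and \eqref{eq:slice} into Lemma \ref{lem:lines} and cancel the common power of $\delta$.
\end{proof}

\subsection{Polynomial and rational families}

Let $x$ have law $\nu$, and suppose first that the family is polynomial. Fix $T$ larger than the diameter of $\Lambda'$. For a unit vector $e\in\R^q$ and $0<h\le T$, consider
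\[
G(t)=t^kF_{\lambda_0+he/t}(x).
\]
This is a polynomial in $t$ of degree at most $k$, and its coefficient of $t^k$ is $F_{\lambda_0}(x)$. All its coefficients are bounded uniformly in $x$, $e$, $h$ and $\lambda_0\in\Lambda'$. We apply Lemma \ref{lem:curves}, keep only $t\in[1/2,1]$, use (S1) to remove the factor $t^k$, and substitute $u=h/t$. This yields
\[
\int_h^{2h}S\bigl(F_{\lambda_0+ue}(x)\bigr)\,du\lesssim h\,\delta^{-\eta}S\bigl(F_{\lambda_0}(x)\bigr).
\]
Summing over $h=2^{-i}T$, $i\ge1$, and integrating in polar coordinates about $\lambda_0$ proves the theorem for polynomial families.

Now let $F_\lambda=P_\lambda/Q_\lambda$ be rational. Take $U$ uniform on $[1,2]$ and independent of $x$, and put
\[
\widetilde F_\lambda(x,U)=\bigl(UP_\lambda(x),\,UQ_\lambda(x)\bigr).
\]
This is a polynomial family of maps $\Omega\times[1,2]\to\R^{m+1}$ of degree at most $k$, so the case already proved applies to it with $\kappa=k(m+1)$. For $\lambda\in\Lambda'$, the quantity $|Q_\lambda|$ is bounded above and away from zero. The map $(y,w)\mapsto(y/w,w)$ is therefore uniformly bi-Lipschitz on the range of $\widetilde F_\lambda$. It sends $\widetilde F_\lambda(x,U)$ to $(F_\lambda(x),UQ_\lambda(x))$, whose last coordinate has bounded conditional density given $x$. By (S1) and (S3),
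\[
S\bigl(\widetilde F_\lambda(x,U)\bigr)\approx\delta^{p-1}S\bigl(F_\lambda(x)\bigr)\qquad(\lambda\in\Lambda').
\]
The factor $\delta^{p-1}$ again appears on both sides of the inequality and cancels. This completes the proof of Theorem \ref{thm:Lp}.

\section{Typical images are the largest: proofs of Theorems \ref{thm:measures} and \ref{thm:sets}}\label{sec:dim}

The constant in Theorem \ref{thm:Lp} depends on neither the measure nor the comparison parameter. We may therefore change both from one scale to the next.

\begin{lem}\label{lem:limsup}
Assume $\Kak_{\kappa+1}$. Let $\nu_j$ be finite measures on $\Omega$, let $\lambda_j$ lie in a compact subset of $\Lambda$, and let $0<\beta\le1$. For all $\lambda\in\Lambda$ outside a set of Hausdorff dimension at most $q-\beta$,
\[
S_j(F_\lambda\nu_j)\le2^{\beta j}S_j(F_{\lambda_j}\nu_j)\qquad\text{for all large }j.
\]
\end{lem}

\begin{proof}
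It is enough to consider $\lambda$ in a compact set $\Lambda''\subset\Lambda$. Choose a compact $\Lambda'\subset\Lambda$ containing all $\lambda_j$ and a neighbourhood of $\Lambda''$. Let $E_j\subset\Lambda''$ be the set where the inequality fails at scale $j$.

On $\Lambda'$, the maps $F_\lambda$ are Lipschitz in $\lambda$, uniformly on $\Omega$. By (S1), for large $j$, the bound $S_j(F_\lambda\nu_j)\gtrsim2^{\beta j}S_j(F_{\lambda_j}\nu_j)$ holds on the $2^{-j}$-neighbourhood of $E_j$. By Theorem \ref{thm:Lp}, that neighbourhood has measure $O(2^{(\eta-\beta)j})$. So $E_j$ is covered by $O(2^{(q-\beta+\eta)j})$ balls of radius $2^{-j}$. Since $\eta>0$ is arbitrary, $\hd\limsup_jE_j\le q-\beta$.
\end{proof}

\subsection{Measures}

Write $M_{\lambda,j}(x)=F_\lambda\mu(D_j(F_\lambda x))$, which is positive for $\mu$-almost all $x$. Define finite measures $\nu_j$ by
\[
d\nu_j=M_{\lambda_0,j}^{-1/p'}\,d\mu .
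\]
Then $F_{\lambda_0}\nu_j(D)=F_{\lambda_0}\mu(D)^{1/p}$ for each $D\in\mathcal D_j$, so $S_j(F_{\lambda_0}\nu_j)=1$. Let $B_{\lambda,j}$ be the set of $x$ with $M_{\lambda,j}(x)>2^{\eps j}M_{\lambda_0,j}(x)$. H\"older's inequality gives
\begin{align*}
\mu(B_{\lambda,j})=\int_{B_{\lambda,j}}M_{\lambda_0,j}^{1/p'}\,d\nu_j
&\le2^{-\eps j/p'}\sum_{D\in\mathcal D_j}F_\lambda\mu(D)^{1/p'}\,F_\lambda\nu_j(D)\\
&\le2^{-\eps j/p'}S_j(F_\lambda\nu_j)^{1/p}.
\end{align*}
Let $0<\beta<\eps/\kappa$ and apply Lemma \ref{lem:limsup} with $\lambda_j=\lambda_0$. Outside a set of $\lambda$ of dimension at most $q-\beta$, we obtain
\[
\mu(B_{\lambda,j})\le2^{-(\eps-\beta\kappa)j/p'}\qquad\text{for all large }j.
\]
For such $\lambda$, the Borel--Cantelli lemma shows that $\mu$-almost every $x$ lies in only finitely many $B_{\lambda,j}$. Letting $\beta\uparrow\eps/\kappa$ proves Theorem \ref{thm:measures}.

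\subsection{Hausdorff and packing dimensions}

Fix $\lambda_0\in\Lambda$. We claim that, for each of the four dimensions,
\begin{equation}\label{eq:compare}
\hd\{\lambda\in\Lambda:\dim F_\lambda X<\dim F_{\lambda_0}X-\eps\}\le q-\eps/\kappa .
\end{equation}

Let $u<\hd F_{\lambda_0}X$. By Frostman's lemma, the analytic set $F_{\lambda_0}X$ carries a probability measure $\sigma$ whose lower local dimension is at least $u$ almost everywhere. By the Jankov--von Neumann selection theorem \cite[Theorem 18.1]{Kec}, we have $\sigma=F_{\lambda_0}\mu$ for a Borel probability measure $\mu$ concentrated on $X$.

Local dimensions may be computed with dyadic cubes at almost every point. Theorem \ref{thm:measures} therefore shows that, outside a set of $\lambda$ of dimension at most $q-\eps/\kappa$, the measure $F_\lambda\mu$ has lower local dimension at least $u-\eps$ almost everywhere. For these $\lambda$ we have $\hd F_\lambda X\ge u-\eps$. Letting $u\uparrow\hd F_{\lambda_0}X$ along a sequence proves \eqref{eq:compare} for $\hd$.

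For the packing dimension, we argue in the same way with upper local dimensions. Here we use that an analytic set of packing dimension greater than $u$ carries a probability measure whose upper local dimension is at least $u$ almost everywhere \cite{Cut,JP}.

\subsection{Box dimensions}

We record a more general statement for use in the next section. Let $X_j\subset\Omega$ be non-empty sets, let $\lambda_j$ lie in a compact subset of $\Lambda$, and let $0<\eps\le m$. Then, outside a set of $\lambda$ of dimension at most $q-\eps/\kappa$,
\begin{equation}\label{eq:covering}
N_{2^{-j}}(F_\lambda X_j)\gtrsim2^{-\eps j}N_{2^{-j}}(F_{\lambda_j}X_j)\qquad\text{for all large }j.
\end{equation}

To see this, let $n_j$ be the number of cubes of $\mathcal D_j$ that meet $F_{\lambda_j}X_j$. For each of them choose one point of $X_j$ that is mapped into it, and let $\nu_j$ be the counting measure on these points. Both the mass of $\nu_j$ and $S_j(F_{\lambda_j}\nu_j)$ equal $n_j$. Apply Lemma \ref{lem:limsup} with $\beta=\eps/\kappa$. For non-exceptional $\lambda$ and large $j$, H\"older's inequality gives
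\[
n_j\lesssim N_{2^{-j}}(F_\lambda X_j)^{1/p'}S_j(F_\lambda\nu_j)^{1/p}
\le N_{2^{-j}}(F_\lambda X_j)^{1/p'}\bigl(2^{\eps j/\kappa}n_j\bigr)^{1/p}.
\]
Since $p'/p=\kappa$, this is \eqref{eq:covering}. Taking $X_j=X$ and $\lambda_j=\lambda_0$ proves \eqref{eq:compare} for both box dimensions.

Finally, apply \eqref{eq:compare} along a sequence of parameters $\lambda_0$ for which $\dim F_{\lambda_0}X\to s$. This gives the exceptional set estimate in Theorem \ref{thm:sets}. The exceptional sets are Lebesgue null, so the almost sure statement follows on letting $\eps\downarrow0$ along a sequence.

\section{Bounds for the Assouad spectrum: proof of Theorem \ref{thm:spectrum}}\label{sec:spectrum}

We begin with (1). We may assume that the profile is positive. Let $0<\alpha<\dim_{\mathrm A}^{\theta,\pi}X$. There are $R_i\downarrow0$, points $x_i\in X$ and parameters $\xi_i$ with $|\xi_i|\le1$ such that the sets
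\[
Y_i=R_i^{-1}\bigl((X\cap B(x_i,R_i))-x_i\bigr)\subset B(0,1)
\]
satisfy $N_{2^{-j_i}}(\pi_{\xi_i}Y_i)\gtrsim2^{\alpha j_i}$, where $2^{-j_i}\approx R_i^{1/\theta-1}$. After passing to a subsequence, the integers $j_i$ are distinct.

Apply \eqref{eq:covering} with $\Omega=B(0,1)$, $X_{j_i}=Y_i$ and $\lambda_{j_i}=\xi_i$, making arbitrary choices at the other scales. For almost all $\lambda$ and all large $i$, it gives
\[
N_{R_i^{1/\theta}}\bigl(\pi_\lambda(X\cap B(x_i,R_i))\bigr)\gtrsim(R_i/R_i^{1/\theta})^{\alpha-\eps}.
\]
The set on the left is covered by boundedly many balls of radius $R_i$ centred in $\pi_\lambda X$. Hence $\as\pi_\lambda X\ge\alpha-\eps$. Letting $\eps\downarrow0$ and $\alpha\uparrow\dim_{\mathrm A}^{\theta,\pi}X$ along sequences proves (1).

The proof of (1) works with $\xi_i=\lambda_0$ for any fixed $\lambda_0$. If $\pi_{\lambda_0}$ is bi-Lipschitz on $X$, it therefore applies to every $\alpha<\as X$. This gives the lower bound in (2).

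For the upper bound, take $a>\as X$ and $b>\ubd X$. For $R=2^{-j}$ and $r=R^{1/\theta}$, let $\nu_j$ be the counting measure on a maximal $r$-separated subset of $X$. Its mass is $O(r^{-b})$. For $D\in\mathcal D_j$, the set $X\cap\pi_{\lambda_0}^{-1}D$ has diameter $O(R)$, so it has $\nu_j$-measure $O((R/r)^a)$. Consequently
\[
S_j(\pi_{\lambda_0}\nu_j)\lesssim r^{-b}(R/r)^{a(p-1)}.
\]
Fix $\beta\in(0,1]$. By Lemma \ref{lem:limsup}, for almost all $\lambda$ and all large $j$,
\[
\max_{D\in\mathcal D_j}\pi_\lambda\nu_j(D)\le S_j(\pi_\lambda\nu_j)^{1/p}
\lesssim R^{-\beta/p}\,r^{-b/p}\,(R/r)^{a/p'}.
\]
Every point of $\pi_\lambda X$ lies within $O(r)$ of an atom of $\pi_\lambda\nu_j$. So the right-hand side also bounds $N_r(\pi_\lambda X\cap B(y,R))$, up to a constant independent of $y$ and $j$. Passing from dyadic to arbitrary $R$ only changes that constant. Since $r^{-1}=(R/r)^{1/(1-\theta)}$ and $R^{-1}=(R/r)^{\theta/(1-\theta)}$, we obtain
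\[
\as\pi_\lambda X\le\frac1p\cdot\frac{b+\beta\theta}{1-\theta}+\frac a{p'}.
\]
Now let $\beta\downarrow0$, $a\downarrow\as X$ and $b\downarrow\ubd X$ along sequences.

\section{A self-similar set with two projected spectra: proof of Theorem \ref{thm:example}}\label{sec:example}

Two of the maps defining $X$ will have the same linear part, so their images coincide in projection along certain directions. The other maps rotate the direction, and can bring it exponentially close to one of these. The choice between the two maps then becomes visible only at a much finer scale, which we can prescribe. Arranging for many such choices to become visible at the same scales fills an interval.

\subsection{Construction of the set}

We use a consequence of the spectral gap of Lubotzky, Phillips and Sarnak \cite{LPS}; see \cite{HRC}. There are $O_1,\dots,O_l\in SO(3)$ and an integer $C$ such that, for every $n\ge1$, the products of at most $Cn$ of these rotations are $2^{-n}$-dense in $SO(3)$ in the operator norm.

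Let $\rho=2^{-J}$, where the integer $J$ is so large that
\[
\rho\le\frac1{2l+3}\qquad\text{and}\qquad s:=\frac{\log(l+2)}{J\log2}<s_0 .
\]
Let $e_1$ be a unit vector in $\R^3$, and let $X\subset\R^3\times\R$ be the attractor of
\begin{align*}
f_0(x,y)&=(\rho x,\ \rho y),\\
f_*(x,y)&=(\rho x+e_1,\ \rho y-1),\\
f_i(x,y)&=(\rho O_ix,\ \rho y+i)\qquad(1\le i\le l).
\end{align*}
Number the positions in a coding sequence from $0$. Suppose that the codings of $(x,y),(x',y')\in X$ first differ at position $n$. Then
\begin{equation}\label{eq:separation}
\tfrac12\rho^n\le|y-y'|\le2(l+1)\rho^n,\qquad|x-x'|\le3\rho^n .
\end{equation}
So the strong separation condition holds, and $X$ is Ahlfors regular of dimension $s$.

Represent a line $V$ by a unit vector $(u,w)\in\R^3\times\R$, and identify $P_V$ with the map $(x,y)\mapsto u\cdot x+wy$. Put
\[
I_s=\{V:|u|<|w|/12\},\qquad I_1=\{V:|w|<|u|/2\}.
\]
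If $V\in I_s$, then \eqref{eq:separation} shows that $P_V$ is bi-Lipschitz on $X$. This proves (1).

\subsection{Lower bound for the Assouad spectrum of projections}

Fix $V\in I_1$. For a finite word $\mathbf i$, let $O_{\mathbf i}\in SO(3)$ be the rotation part of the corresponding composition, and write
\[
\gamma(\mathbf i)=u\cdot O_{\mathbf i}e_1-w .
\]
The maps $f_0$ and $f_*$ have the same linear part. Hence changing the letter that follows $\mathbf i$ from $0$ to $*$ adds exactly $\rho^{|\mathbf i|}\gamma(\mathbf i)$ to the projected point, whatever letters come later.

The function $O\mapsto u\cdot Oe_1-w$ is $1$-Lipschitz on $SO(3)$. Its range contains $[-1/3,1/3]$, because $|w|<|u|/2$ and $|u|>2/3$. Put $L=CJ$. Using the letter $0$ for padding, we obtain the following steering property: any word can be extended by any prescribed number of letters, at least $Ln$, so that $\gamma$ comes within $\rho^n$ of any prescribed value in $[-1/3,1/3]$.

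Let $n\ge1$, and set
\[
d_b=(2L+2)^{J-b}\,n\quad(0\le b\le J),\qquad N=d_0 .
\]
For $1\le b\le J$, let the $b$th \emph{block} consist of the $n$ positions starting at $N-d_b$. The number of positions between this block and the preceding one, or before it when $b=1$, is at least
\[
d_{b-1}-d_b-n\ge2Ld_b\ge L(d_b+n).
\]
We fill these gaps from left to right. By the steering property, we can arrange that the value $\gamma_b$ of $\gamma$ throughout the $b$th block satisfies
\begin{equation}\label{eq:steer}
|\gamma_b-2^{-b}\rho^{d_b}|\le\rho^{d_b+n}.
\end{equation}
The blocks themselves will contain only the letters $0$ and $*$, which do not affect any $\gamma_b$. All positions after the last block receive the letter $0$.

Write $\sigma_{b,i}=1$ if the $i$th letter of the $b$th block is $*$, and $\sigma_{b,i}=0$ otherwise, for $0\le i<n$. Let $c\in P_VX$ be the projected point for which all $\sigma_{b,i}$ vanish. By \eqref{eq:steer}, every choice of these digits produces a point of $P_VX$ of the form
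\[
c+\sum_{b=1}^J\sum_{i=0}^{n-1}\sigma_{b,i}\,\rho^{N-d_b+i}\gamma_b
=c+\rho^N\sum_{b=1}^J\sum_{i=0}^{n-1}\sigma_{b,i}\,2^{-b-Ji}+E,
\]
where $|E|\le2J\rho^{N+n}$. The exponents $b+Ji$ take each of the values $1,\dots,Jn$ exactly once. The last double sum therefore runs over all multiples of $2^{-Jn}=\rho^n$ in $[0,1)$. Thus every point of $[c,c+\rho^N]$ lies within $(2J+1)\rho^{N+n}$ of $P_VX$.

The number $\theta_0=N/(N+n)<1$ depends on neither $n$ nor $V$. If $\theta\ge\theta_0$ and $R=\rho^N$, then $R^{1/\theta}\ge\rho^{N+n}$, and so
\[
N_{R^{1/\theta}}\bigl(P_VX\cap B(c,R)\bigr)\gtrsim R/R^{1/\theta}.
\]
Letting $n\to\infty$ gives $\as P_VX=1$. This proves (2) and completes the proof of Theorem \ref{thm:example}.

\end{document}
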